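\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{claim}[theorem]{\bf Claim}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{question}[theorem]{\bf Question}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\title{Longest rainbow cycles and paths in properly edge-coloured complete graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An edge-coloured graph is rainbow if no colour appears on it twice. Alon, Pokrovskiy and Sudakov showed that every properly edge-coloured $K_n$ contains a rainbow cycle of length $n-O(n^{3/4})$, and asked for the true error term. Recently Bowtell, Montgomery, M\"uyesser and Pokrovskiy reduced this term to an unspecified constant. We prove that for large $n$ there is always a rainbow cycle of length at least $n-2$, which is best possible. We also prove that for large $n$ the example of Maamoun and Meyniel is the only proper edge-colouring of $K_n$ without a rainbow Hamiltonian path. Our main tool says that, once a small fraction of the edges of a nearly optimal colouring is discarded, every short integer relation between the remaining edges can be realised by a small switching which avoids any given small set of vertices and colours.
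\end{abstract}

\section{Introduction}
An edge-colouring is \emph{proper} if the edges of each colour form a matching, and a subgraph is \emph{rainbow} if no two of its edges have the same colour. A proper edge-colouring of $K_n$ needs at least $n-1$ colours, and those with exactly $n-1$ colours are the \emph{$1$-factorizations}. This paper is about the longest rainbow cycle and the longest rainbow path which a properly coloured $K_n$ must contain. The problem is a close relative of the Ryser--Brualdi--Stein conjecture on transversals in Latin squares, with the added difficulty that the subgraph has to be connected.

The basic example is due to Maamoun and Meyniel~\cite{MM}. Take $\mathbb F_2^k$, $k\geq2$, as the vertex set and give the edge $xy$ the colour $x+y$. We call this the \emph{binary colouring}. The colours along a path add up to the sum of its two ends, whereas all the colours add up to zero. So there is no rainbow Hamiltonian path, contrary to a conjecture of Hahn~\cite{Hahn}. Andersen~\cite{And} conjectured that a rainbow path on $n-1$ vertices always exists. For cycles, the following was asked in 2007.

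\begin{question}[Akbari, Etesami, Mahini and Mahmoody, \cite{AEMM}]\label{Question}
Does every $1$-factorization of $K_n$ have a rainbow cycle of length at least $n-2$?
\end{question}

The first bounds for cycles in proper colourings were $n/2-1$ in \cite{AEMM} and $(4/7-o(1))n$ in \cite{GRSS}. Alon, Pokrovskiy and Sudakov~\cite{APS} obtained $n-24n^{3/4}$. They asked for the correct second order term, and suggested that it might be $-1$. Balogh and Molla~\cite{BM} improved their bound to $n-O(\sqrt n\log n)$. The strongest results so far are those of Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP}, which build on Montgomery's work~\cite{Mont} on transversals. For large $n$ they found a rainbow cycle of length at least $n-C$, where $C$ is some absolute constant. They also proved Andersen's conjecture for large $n$, and found a rainbow Hamiltonian path whenever there are at least $n$ colours.

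We determine the second order term exactly.

\begin{theorem}\label{TheoremCycle}
If $n$ is sufficiently large, then every properly edge-coloured $K_n$ has a rainbow cycle of length at least $n-2$.
\end{theorem}

This answers Question~\ref{Question} for large $n$, and does so for all proper colourings. The bound is attained for infinitely many $n$. Indeed, delete two vertices from the binary colouring, so that $n=2^k-2$. The colours of a rainbow cycle add up to zero, and hence so do those of the $n+1$ non-zero vectors which the cycle does not use. There is at least one such vector, so there are at least three, and the cycle has length at most $n-2$.

For paths, the same method finds all the exceptions to Hahn's conjecture among large proper colourings.

\begin{theorem}\label{TheoremPath}
If $n$ is sufficiently large, then a properly edge-coloured $K_n$ has a rainbow Hamiltonian path unless its colouring is isomorphic to the binary colouring.
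\end{theorem}

Both theorems rest on a general statement about switchings. The \emph{points} of a properly coloured graph are its vertices and its colours. We identify an edge with the \emph{triple} formed by its two ends and its colour. Two points $p,q$ lie in at most one triple, and if they lie in one then $p\circ q$ denotes its third point. A set of points is \emph{matchable} if it is a disjoint union of triples. A non-empty properly coloured graph is \emph{$\eps$-full} if it has at most $n$ vertices and at most $n$ colours, and for each point $p$ there are at least $(1-\eps)n$ vertices $t$ for which $p\circ t$ is defined. We identify a set of points with the formal sum of its elements.

If $P\cup A$ and $P\cup B$ are both matchable, where $P$ is disjoint from $A\cup B$, then $A-B$ is a signed sum of triples. We prove a robust converse.

\begin{theorem}\label{TheoremExchange}
Let $0<\gamma\leq10^{-3}$ and let $n$ be sufficiently large. Every $n^{-\gamma}$-full graph $G$ has a $9n^{-\gamma/8}$-full subgraph $G^*$ with the following property. Let $A,B$ be disjoint sets of points such that $A-B$ is a signed sum of $r\leq\log^3n$ triples of $G^*$, and let $F$ be any set of at most $n^{1-\gamma}/2$ points. Then there is a set $P$ of $O(r)$ points, disjoint from $A\cup B\cup F$, such that $P\cup A$ and $P\cup B$ are both matchable in $G$.
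\end{theorem}

The idea of extracting algebraic structure from an arbitrary colouring through its switchers is due to Montgomery~\cite{Mont}. Absorbers for zero-sum sets were developed in groups by M\"uyesser and Pokrovskiy~\cite{MP}. Turning integer relations into switchings, and absorbing every admissible leftover at once, are themes from design theory \cite{Kee,DP}. Our proofs do not use the theorems of these papers or of \cite{BMMP}. The four results which we do quote are stated where they are needed.

\subsection*{Notation}
Throughout, $0<\gamma\leq 10^{-3}$ is fixed, $n$ is sufficiently large, and implied constants depend only on $\gamma$. Logarithms are to base $2$, and we ignore rounding when it is irrelevant. The points of a path are its vertices and the colours of its edges. A \emph{path forest} is a union of vertex-disjoint paths, which may be single vertices.

Deleting $k$ points from an $\eps$-full graph leaves an $(\eps+2k/n)$-full graph. A \emph{connector} for two vertices $x,y$ is a set $\{v,x\circ v,y\circ v\}$, where $xvy$ is a path. A connector meets at most two others for the same pair. So in an $o(1)$-full graph any two vertices have at least $n/4$ disjoint connectors.

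\section{Switchings in nearly complete coloured graphs}
Here we prove Theorem~\ref{TheoremExchange}. We start with a lemma which finds short closed walks without conflicts. It is a variant of Janzer's counting method~\cite{Jan}, with the weights used by Janzer and Sudakov~\cite{JS}.

\begin{lemma}\label{LemmaWalk}
There is $k_0=k_0(\gamma)$ such that the following holds. Let $\mathcal B$ be a non-empty loopless multigraph with at most $n^7$ nodes, none of them isolated. Suppose that each node or edge $x$ carries a set $Y(x)$, and that each edge $e$ carries a further set $Z(e)$. Assume that for every edge $e$ and node $u$, the set $Y(e')\cup Y(u')$ meets $Z(e)$ for at most an $n^{-\gamma/3}$ fraction of the edges $e'=uu'$ at $u$.

Then there is a closed walk $u_0e_0u_1\dots u_{2k-1}e_{2k-1}u_0$ with $2\leq k\leq k_0$ in which $Z(e_i)$ is disjoint from $Y(e_j)$ for $j\neq i$, and from $Y(u_j)$ for $j\notin\{i,i+1\}$ (indices modulo $2k$).
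\end{lemma}
\begin{proof}
Give each edge $uv$ the weight $(d(u)d(v))^{-1/2}$, and each walk the product of the weights of its edges. The weighted adjacency matrix $N$ is symmetric, its eigenvalues $\lambda_i$ lie in $[-1,1]$, and one of them is $1$. Thus $s(j)=\sum_i|\lambda_i|^j$ lies between $1$ and $n^7$. The closed walks of length $2k$ have total weight $s(2k)$. Consider the sequence $k_1=2$, $k_{i+1}=2k_i+1$. The ratios $s(k_i-1)/s(2k_i)$ telescope, so one of the first $50/\gamma$ terms $k$ of the sequence satisfies
\begin{equation}\label{EqTrace}
s(k-1)\leq n^{\gamma/7}s(2k).
\end{equation}

Say that a walk of length $\ell\geq2$ \emph{clashes} if its first edge $e$, last edge $e'$ and last node $u'$ satisfy $(Y(e')\cup Y(u'))\cap Z(e)\neq\emptyset$. Let $\pi(u,v)$ be the probability that the simple random walk of length $\ell$ from $u$ clashes and ends at $v$. Then $\sum_v\pi(u,v)\leq n^{-\gamma/3}$ by assumption, and $\sum_ud(u)\pi(u,v)\leq d(v)$ by stationarity. The clashing walks from $u$ to $v$ have total weight $M_\ell(u,v)=\pi(u,v)\sqrt{d(u)/d(v)}$. For a unit vector $x$, the Cauchy--Schwarz inequality gives
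$$|x^TM_\ell x|^2\leq\Big(\sum_{u,v}\pi(u,v)x_u^2\Big)\Big(\sum_{u,v}\frac{d(u)\pi(u,v)}{d(v)}x_v^2\Big)\leq n^{-\gamma/3}.$$
Now let $\ell\leq k+1$. The closed walks of length $2k$ whose first $\ell$ edges clash have total weight $\operatorname{tr}(M_\ell N^{2k-\ell})$. Evaluating the trace in an orthonormal eigenbasis of $N$, we see that this is at most $n^{-\gamma/6}s(k-1)$.

Weights are invariant under rotating and reversing closed walks, and $4k^2n^{-\gamma/6}s(k-1)<s(2k)$ by (\ref{EqTrace}). Hence some closed walk of length $2k$ has no clashing segment of length at most $k+1$ in either direction. Every $e_j$ with $j\neq i$, and every $u_j$ with $j\notin\{i,i+1\}$, ends such a segment beginning with $e_i$. So this walk is as required.
\end{proof}

Let $G$ be $n^{-\gamma}$-full. A \emph{sun} is specified by an ordered edge $xy$, of colour $c$ say, and three vertices $t_1,t_2,t_3$. Its \emph{centre} is $\{x,y,c\}$ and its \emph{rim} is
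$$(t_1,\ x\circ t_1,\ t_2,\ y\circ t_2,\ t_3,\ c\circ t_3).$$
We require that these nine points are defined and distinct. They are then partitioned by three triples, the \emph{spokes}. Note that a given point occupies a given one of the nine positions in at most $n^4$ suns.

An \emph{absorber} for a sun with rim $S$ is a set $P$ of at most $30k_0$ points, disjoint from $S$, such that $P$ and $P\cup S$ are both matchable. For example, the centre is an absorber. A sun $\sigma$ is \emph{fragile} if some set $F_\sigma$ of at most $n^{1-\gamma}$ points meets all its absorbers.

\begin{lemma}\label{LemmaSun}
At most $n^{5-\gamma/2}$ suns are fragile.
\end{lemma}
\begin{proof}
Suppose not. We define a bipartite multigraph $\mathcal B$ whose nodes are $6$-tuples of points. Take a fragile sun $\sigma$ with rim $(s_1,\dots,s_6)$ and a tuple of vertices $u=(p_1,\dots,p_6)$, and put $u'=(s_1\circ p_1,\dots,s_6\circ p_6)$. If $u'$ is defined, the $21$ points of $\sigma,u,u'$ are distinct, and $u,u'$ avoid $F_\sigma$, then join $u$ to $u'$ by an edge labelled $\sigma$. Notice that $u$, $u'$ and the rim together form a matchable set.

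Each fragile sun labels $(1-o(1))n^6$ edges, and there are at most $2n^6$ nodes. By repeatedly deleting nodes of small degree, we pass to a non-empty subgraph of minimum degree at least $n^{5-\gamma/2}/4$.

For a node $u$ let $Y(u)$ be its set of points. For an edge $e=uu'$ labelled $\sigma$, let $Y(e)$ be the set of points of $\sigma$, and let $Z(e)=Y(e)\cup Y(u)\cup Y(u')\cup F_\sigma$. An edge at a given node is determined by its label, and each point of its other end determines a point of the rim. So a given point lies in the label or the other end of at most $15n^4$ edges at a given node. The fraction in Lemma~\ref{LemmaWalk} is therefore $O(n^{-\gamma/2})$.

Take the closed walk from that lemma, and let $\sigma_i$ be the label of $e_i$, with rim $S_i$. The nodes and the labels of the walk are pairwise disjoint sets of points. Let $P$ consist of the points of all the nodes and of $\sigma_1,\dots,\sigma_{2k-1}$. Then $|P|\leq30k_0$, and $P$ avoids $S_0$ and $F_{\sigma_0}$.

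To see that $P$ is matchable, use $u_i\cup S_i\cup u_{i+1}$ and the centre of $\sigma_i$ for each odd $i$, and the spokes of $\sigma_i$ for each even $i\neq0$. To see that $P\cup S_0$ is matchable, use $u_i\cup S_i\cup u_{i+1}$ for each even $i$, the centre of $\sigma_i$ for each even $i\neq0$, and the spokes of $\sigma_i$ for each odd $i$. So $P$ is an absorber for $\sigma_0$ avoiding $F_{\sigma_0}$, a contradiction.
\end{proof}

We now realise an arbitrary short relation by replacing each of its triples with a random sun.

\begin{proof}[Proof of Theorem~\ref{TheoremExchange}]
Call a triple \emph{bad} if it is the centre of more than $n^{3-\gamma/4}$ fragile suns. By Lemma~\ref{LemmaSun} there are at most $n^{2-\gamma/4}$ bad triples. Form $G^*$ by deleting the bad edges, and also the at most $3n^{1-\gamma/8}$ points which lie in more than $n^{1-\gamma/8}$ bad triples. Then $G^*$ is $9n^{-\gamma/8}$-full.

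Write $A-B=\sum_{i=1}^r\pm e_i$ with triples $e_i$ of $G^*$. The occurrences of points in this sum can be split into classes as follows. There is one single positive occurrence of each point of $A$, and one single negative occurrence of each point of $B$. Every other class is a pair of occurrences of one point with opposite signs. For each class, with point $p$ say, choose independently a uniformly random vertex $t$ for which $p\circ t$ is defined in $G$. Call $\{t,p\circ t\}$ the \emph{link} of the class.

With probability $1-O(r^2/n+r|F|/n)$ the links are disjoint from each other, from $F$ and from all the $e_i$. In that case the three links belonging to $e_i$ form the rim of a sun with centre $e_i$. The probability that they form a fragile sun is at most $8n^{-\gamma/4}$. So we can fix a choice in which the links are disjoint as above and none of the $r$ suns is fragile. One by one, choose absorbers for these suns which avoid $A\cup B\cup F$, the links and each other. Let $P$ be the union of all the links and absorbers.

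Each point of $A$ forms a triple with the link of its single occurrence. The remaining links are partitioned by the rims of the negative terms $e_i$, and each of these rims is matchable together with its absorber. The absorbers of the positive terms are matchable by themselves. Thus $P\cup A$ is matchable, and by symmetry so is $P\cup B$.
\end{proof}

\section{Absorbing path}
In this section and the next, $G$ is $n^{-\gamma}$-full and $\eps=9n^{-\gamma/8}$. We fix a subgraph $G^*$ as in Theorem~\ref{TheoremExchange} and call it the \emph{core}. We also fix a core vertex $v_0$.

A \emph{vector} is a formal integer combination $z$ of core points, and $|z|$ is the sum of the absolute values of its coefficients. Let $\|z\|$ be the least $r$ such that $z$ is a signed sum of $r$ core triples, or $\infty$ if there is no such $r$. We call $\|y-z\|$ the \emph{distance} between $y$ and $z$. Give each colour weight $1$ and each vertex weight $-1/2$, and extend this to a linear function $\wt$. Triples have weight zero, so vectors at finite distance have equal weights. For a set $U$ of core points, put
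$$\overline U=\sum_{\text{colours }c\in U}c+2\sum_{\text{vertices }v\in U}v.$$
If two rainbow paths have the same ends and their point sets differ by removing $U$, then $\overline U$ is a signed sum of triples. Our aim is a path for which a converse holds.

\begin{lemma}\label{LemmaAbsorber}
Let $X$ be a set of at most $3n^{1-2\gamma}$ core points, and let $F$ be a set of at most $n^{0.9}$ other points. There is a rainbow path $Q$ in $G$ with $o(n)$ points, which contains $X$, avoids $F$, has its ends outside $X$, and has the following property. For every $U\subseteq X$ with $\|\overline U\|\leq n^{0.95}$, there is a rainbow path with the same ends as $Q$ whose points are exactly the points of $Q$ outside $U$.
\end{lemma}

We first show that the core behaves like an abelian group, up to small distances. For the rest of this section, $\circ$ refers to core triples.

\begin{lemma}\label{LemmaArithmetic}
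Let $z$ be a vector.
\begin{enumerate}[(a)]
\item If $\wt(z)=0$, then $\|z-(u-u')\|=O(|z|)$ for some core vertices $u,u'$. Moreover, there is an injection $t\mapsto t'$ from a set of $(1-O(\eps))n$ core vertices to the core vertices, with $\|t'-t-z\|=O(|z|)$.
\item If $\wt(z)=-1$, then there is such an injection with $\|t+t'-z\|=O(|z|)$.
\item If $\wt(z)=s\geq3$ is an integer and $|z|=O(1)$, then outside any set $F$ of $o(n)$ points there is a set $T$ of $s$ core colours with $\|T-z\|=O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $z=u-u'$, then the map $t\mapsto t'=u'\circ(u\circ t)$ is injective, is defined for all but $O(\eps n)$ core vertices, and satisfies $\|t'-t-z\|\leq2$. By composing two such maps and evaluating at one vertex, we see that a sum of two differences of vertices is within distance $4$ of a single difference. For general $z$, replace each colour by minus the sum of the ends of one of its core edges. The result is within distance $|z|$ of $z$. It is a sum of at most $|z|$ differences, which we merge one at a time.

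(b) Fix a core colour $c$. Apply $t\mapsto c\circ t$, and then the map given by (a) for $z+c$.

(c) By choosing $s-3$ of the colours arbitrarily and adding them to $F$, we may assume that $s=3$. Fix a core colour $c$, and use (b) to find vertices with $\|u+u'-(2c-z)\|=O(1)$. For uniformly random core vertices $x,y$, consider the colours $x\circ y$, $u\circ(c\circ x)$ and $u'\circ(c\circ y)$. With probability $1-o(1)$ they are defined, distinct and outside $F$. Their sum is within distance $5$ of $2c-u-u'$.
\end{proof}

By (a), every vector $z$ is within distance $O(|z|)$ of a vector of the form $-2\wt(z)v_0+u-u'$. We call vectors of this form \emph{reduced}. There are at most $n^2$ of them of each weight, and this lets us introduce coordinates.

\begin{lemma}\label{LemmaCoordinates}
There are $K=O(\log n)$, vectors $g_0,\dots,g_K$, and a linear map $w=(w_0,\dots,w_K)$ from vectors to $\frac12\mathbb Z\times\mathbb Z^K$ with the following properties, where $\phi(x)=\sum_jx_jg_j$.
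\begin{enumerate}[(a)]
\item $g_0=-2v_0$, each other $g_j$ is a difference of two core vertices, and $w_0=\wt$.
\item Each core point $p$ has $|w_j(p)|\leq1$ for all $j$, and $\|p-\phi(w(p))\|=O(\log^2n)$.
\item There is a set $D$ of $O(\log^2n)$ non-zero vectors of the form $w(e)$, with $e$ a core triple, such that $w(e)$ is a $\{0,\pm1\}$-combination of $D$ for every core triple $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a maximal sequence $g_1,\dots,g_K$ of differences of core vertices such that every non-trivial $\{0,\pm1\}$-combination $z$ of them has $\|z\|>\log^2n$. If $K>2\log n$, then two subset sums of the first $\lfloor2\log n\rfloor+1$ terms are within distance $O(\log n)$ of the same reduced vector, which is impossible. So $K\leq2\log n$. By maximality, each difference $u-u'$ is within distance $\log^2n$ of a $\{0,\pm1\}$-combination of the sequence. Each core point $p$ is within distance $O(1)$ of some $\wt(p)g_0+u-u'$, and this defines $w(p)$.

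Let $D$ be a maximal set of vectors $w(e)$ whose subset sums are all distinct. Maximality gives the required combinations. Each $w(e)$ lies in $\{0\}\times\{-3,\dots,3\}^K$, so $2^{|D|}\leq(6|D|+1)^K$ and $|D|=O(\log^2n)$.
\end{proof}

A \emph{gadget} is a collection of rainbow path forests in $G$, its \emph{states}, which have the same vertex set and whose paths have the same pairs of ends. It comes with a set of \emph{private} points, consisting of its vertices and of some colours which occur in every state. We say that a state \emph{uses} $A$ if $A$ is its set of non-private colours. A \emph{switch} for two disjoint sets of colours $A,B$ is a gadget with two states, one using $A$ and the other using $B$.

\begin{lemma}\label{LemmaSwitch}
Let $A,B$ be disjoint sets of core colours with $\|A-B\|=r\leq\log^3n$, and let $|F|\leq n^{1-\gamma}/2$. Then there is a switch for $A,B$ with $O(r)$ private points, all outside $F$.
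\end{lemma}
\begin{proof}
Theorem~\ref{TheoremExchange} gives two rainbow matchings on the same vertex set, with point sets $P\cup A$ and $P\cup B$. Their union consists of common edges and alternating cycles. We apply the standard zigzag construction (see e.g.\ \cite{KO}). For each alternating cycle $x_0x_1\dots x_{2k-1}$ and each $0<i<k$, join $x_i$ to $x_{2k-i}$ by a connector made of new points outside $F$. Together with these connectors, each of the two perfect matchings of the cycle forms a path from $x_0$ to $x_k$ through all its vertices.
\end{proof}

Let $h$ be a vector of weight $3$ or $4$ with $|h|\leq8$. An \emph{$h$-token} is a set of core colours within distance $\lambda$ of $h$. Here $\lambda$ is a constant, chosen so that Lemma~\ref{LemmaArithmetic}(c) supplies an $h$-token outside any $o(n)$ points. We make tokens of the same type interchangeable by Montgomery's method of distributive absorption.

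\begin{lemma}[Montgomery, {\cite[Lemma 2.8]{MontTrees}}]\label{LemmaTemplate}
For all sufficiently large $k$ there is a bipartite graph of maximum degree at most $40$, with classes $I$ and $Y\cup Z$ where $|I|=3k$ and $|Y|=|Z|=2k$, which has a perfect matching between $I$ and $Y\cup Z'$ for every $Z'\subseteq Z$ of size $k$.
\end{lemma}

\begin{lemma}\label{LemmaTokens}
Suppose that we are given $m$ disjoint $h$-tokens, a number $0\leq m'\leq m$ and a set $F$, where $m,|F|\leq n^{1-3\gamma/2}$. There is a gadget with $O(m+1)$ private points, all outside $F$ and the tokens, such that the union of any $m'$ of the tokens is used by one of its states.
\end{lemma}
\begin{proof}
All the points chosen below avoid $F$, the tokens and all earlier choices.

First we build a \emph{selector} for given tokens $T_1,\dots,T_\ell$, where $\ell\leq40$. This is a gadget with $O(1)$ private points which, for each $i$, has a state using $T_i$. Greedily find a rainbow $K_{84}$ in the core, and label its vertices by $u$, $u'$ and the non-zero residues modulo $83$. For $i\leq\ell$ let $B_i$ be the set of colours of the path $u,i,2i,\dots,82i,u'$. These paths are edge-disjoint, so the sets $B_i$ are disjoint. They have the same vertices and ends, so $\|B_i-B_1\|=O(1)$. By Lemma~\ref{LemmaArithmetic}(c) there is a set $E$ of new core colours with $\|E-(B_1-T_1)\|=O(1)$. For each $i$, Lemma~\ref{LemmaSwitch} gives a switch for $T_i\cup E$ and $B_i$.

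In state $i$ of the selector we take the $i$th path of the clique, let the $i$th switch use $T_i\cup E$, and let the $j$th switch use $B_j$ for each $j\neq i$. The colours of $E$ and of all the $B_j$ occur once in every state, and we declare them private.

Now take the graph of Lemma~\ref{LemmaTemplate} with $m\leq k=O(m+1)$. Assign the given tokens to $m$ nodes of $Z$. Assign new $h$-tokens to $k-m'$ other nodes of $Z$ and to all nodes of $Y$, and delete the rest of $Z$. For each node of $I$ build a selector for its neighbours. Any $m'$ of the given tokens, together with all the new ones, can be matched to $I$. This matching chooses a state of each selector. So the selectors form the required gadget, with the new tokens as further private colours.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemmaAbsorber}]
Again all the points we choose avoid $X$, $F$ and all earlier choices. There will be $O(n^{1-2\gamma}\log^4n)$ of them, so the preceding lemmas apply throughout. Call $U\subseteq X$ \emph{admissible} if $\|\overline U\|\leq n^{0.95}$.

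For each vertex $v\in X$ choose a triangle $vx_vy_v$ in the core, with colours $a_v=v\circ x_v$, $b_v=v\circ y_v$ and $d_v=x_v\circ y_v$. The path for $U$ will contain $x_vvy_v$ if $v\notin U$, and the edge $x_vy_v$ if $v\in U$. The colours which remain to be used are
$$L(U)=\{\text{colours in }X\setminus U\}\cup\{d_v:v\in X\setminus U\}\cup\{a_v,b_v:v\in U\}.$$
It is enough to build a gadget which has a state using $L(U)$ for every admissible $U$. Indeed, we can then join the paths of this gadget and the paths $x_vvy_v$ into one path by connectors.

Since $\|d_v-a_v-b_v-2v\|\leq3$, every admissible $U$ satisfies $\|L(\emptyset)-L(U)\|\leq M$, where $M=n^{0.95}+3|X|$. By Lemma~\ref{LemmaCoordinates}(c) it follows that
\begin{equation}\label{EqCombination}
w(L(\emptyset))=w(L(U))+\sum_{d\in D}m_d\,d\qquad\text{for some integers with }|m_d|\leq M.
\end{equation}
We make a list of \emph{items} $(A_i,x_i)$, where $x_i\in\mathbb Z^{K+1}$. There is one item $(\{c\},w(c))$ for each colour $c$ which lies in $X$ or is one of the $a_v,b_v,d_v$. There are also $M$ items $(\emptyset,d)$ and $M$ items $(\emptyset,-d)$ for each $d\in D$. By Lemma~\ref{LemmaCoordinates}(b), every item has $\|A_i-\phi(x_i)\|=O(\log^2n)$.

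Put $h_j=g_j+3g_0$ for $0\leq j\leq K$, and $h_{K+1}=3g_0$. Extend each $x_i$ by the coordinate $x_{i,K+1}=-\sum_{j\leq K}x_{ij}$, so that $\phi(x_i)=\sum_{j\leq K+1}x_{ij}h_j$. For each $i$ and $j$ choose $|x_{ij}|$ new $h_j$-tokens, said to have \emph{type} $j$. Put their colours into a set $T_i^+$ if $x_{ij}>0$, and into a set $T_i^-$ if $x_{ij}<0$. Then $\|A_i+T_i^--T_i^+\|=O(\log^2n)$, so we can take a switch for $A_i\cup T_i^-$ and $T_i^+$.

Given a set $J$ of items, let the $i$th switch use $A_i\cup T_i^-$ if $i\in J$, and $T_i^+$ otherwise. The number of tokens of type $j$ which are left unused is
\begin{equation}\label{EqUnused}
\sum_i\max(-x_{ij},0)+\sum_{i\in J}x_{ij}.
\end{equation}
Let $m'_j$ be this number when $J$ consists of the items of the colours in $L(\emptyset)$. For each $j$, apply Lemma~\ref{LemmaTokens} to the tokens of type $j$ with $m'=m'_j$.

Now let $U$ be admissible. Let $J$ consist of the items of the colours in $L(U)$ and, for each $d$, of $|m_d|$ items $(\emptyset,\pm d)$ with the sign of $m_d$. By (\ref{EqCombination}), the number (\ref{EqUnused}) equals $m'_j$ for every $j$. So the gadgets from Lemma~\ref{LemmaTokens} can use exactly the tokens which the switches leave. All the switches and these gadgets together, with the tokens declared private, form a gadget which has a state using $L(U)$.
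\end{proof}

\section{Rainbow path forest}
Next we cover the points outside the absorbing path. The number of uncovered points must be much smaller than the size of that path, and hence much smaller than the irregularity caused by deleting it. We therefore regularise first, in the spirit of the boosting argument of \cite{GKLO}, and then use the following case of a theorem of Molloy and Reed.

\begin{theorem}[Molloy and Reed, \cite{MR}]\label{TheoremMR}
Suppose that a $3$-uniform hypergraph has maximum degree at most $\Delta$ and that any two of its vertices lie in at most one edge. Then its edges can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.
\end{theorem}

\begin{lemma}\label{LemmaForest}
Let $G'$ be an $o(1)$-full graph whose numbers of vertices and colours differ by $O(n^{0.9})$. Then $G'$ has a spanning rainbow path forest which has $O(n^{0.9})$ paths and misses $O(n^{0.9})$ colours.
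\end{lemma}
\begin{proof}
We may assume that there are exactly $m$ vertices and $m$ colours. Form a $3$-partite hypergraph on two copies of the vertex set and one copy of the colour set. Its edges, which we call \emph{arcs}, are the triples $(x,y,x\circ y)$ over all ordered edges $xy$. Two elements lie in at most one arc, and all degrees are between $(1-\xi)m$ and $m$, where $\xi=1/20$.

We find weights $\omega\in[1/2,3/2]$ on the arcs for which all weighted degrees are equal. Start with all weights $1$. Given weights with degrees $d(p)$ and average degree $\bar d$, put $g(p)=(\bar d-d(p))/m$. Then $g$ sums to zero on each of the three parts. Add $g(x)+g(y)+g(c)$ to the weight of each arc $(x,y,c)$. The arcs at $p$ cover each of the other two parts once, apart from at most $\xi m$ elements. So the new degree of $p$ differs from $\bar d$ by at most $3\xi m\max|g|$, and the new function $g$ has maximum at most $6\xi\max|g|\leq\frac12\max|g|$. Initially $\max|g|\leq\xi$. Thus the iteration converges, and it changes each weight by at most $6\xi$. Let $d=\Theta(n)$ be the common degree in the limit.

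Give the vertices independent uniformly random labels modulo $r=n^{0.1}$. If the label of $y$ is one more than that of $x$, keep the arc $(x,y,c)$ independently with probability $\omega(x,y,c)/2$, and otherwise discard it. Each degree is a sum of independent indicators with total mean $\Delta=d/2r$. (For a vertex, condition on its label. For a colour, group together the two arcs of each edge, at most one of which is kept.) By the Chernoff bound, there is an outcome in which all degrees are $(1\pm n^{-0.4})\Delta$.

Theorem~\ref{TheoremMR} now gives a matching of $m-O(n^{0.9})$ kept arcs. It is a rainbow union of disjoint directed paths and cycles, and each cycle has length at least $r$. Delete one edge from each cycle, and add the uncovered vertices as trivial paths.
\end{proof}

Call a connector for two vertices $x,y$ of $G$ a \emph{core connector} if it consists of core points and if, when $x,y$ are both core vertices, its two edges are core edges. Any two vertices have $n/4$ disjoint core connectors. If $x,y$ are core vertices, then a core connector $S$ for them satisfies
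\begin{equation}\label{EqConnector}
\|\overline S+x+y\|\leq2.
\end{equation}
The following lemma is all that we will need about long paths.

\begin{lemma}\label{LemmaCompletion}
Suppose that the numbers of vertices and colours of $G$ differ by at most one. Let $a,b$ be distinct vertices. Let $W$ and $X_0$ be disjoint sets of at most $\sqrt n$ other points, where $X_0$ consists of core points. Suppose that we are given a list of at most $n^{10}$ families, each consisting of $n^{0.99}$ disjoint sets of at most three core points. Then there are disjoint sets of core points $X\supseteq X_0$ and $U_0$, avoiding $W\cup\{a,b\}$ and with $|U_0|=O(n^{0.9})$, such that the following hold.
\begin{enumerate}[(i)]
\item $X$ contains $n^{0.95}$ members of each family in the list, and $n^{0.95}$ disjoint core connectors for each pair of vertices.
\item There is a walk from $a$ to $b$ which uses no point of $W$, each point of $U_0$ twice, and every other point of $G$ once.
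\item If $U\subseteq X$ and $\|\overline{U_0}+\overline U\|\leq n^{0.95}$, then there is a rainbow path from $a$ to $b$ whose points are exactly the points of $G$ outside $W\cup U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add to the list a family of core connectors for each pair of vertices. For each colour, add also a family of pairs of core vertices which are joined by an edge of that colour. Choose each core point independently with probability $n^{-2\gamma}$. Remove $W\cup\{a,b\}$, add $X_0$, and call the result $X'$. By the Chernoff bound we may assume that $|X'|\leq3n^{1-2\gamma}$ and that $X'\setminus X_0$ contains $n^{0.98}$ members of each family. Apply Lemma~\ref{LemmaAbsorber} to $X'$, with $F=W\cup\{a,b\}$, to get a path $Q$.

Delete $F$ and the points of $Q$ from $G$, and apply Lemma~\ref{LemmaForest} to what remains. For each colour missed by the resulting forest, choose an edge of that colour with both ends in $X'\setminus X_0$. Then use core connectors inside $X'\setminus X_0$ to join $a$, the path $Q$, the paths of the forest, these edges, and $b$, in this order. We make $O(n^{0.9})$ choices, so we can ensure that the chosen points of $X'$ are distinct. Let $U_0$ be the set of these points and put $X=X'\setminus U_0$.

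Then (i) holds, and the walk just built satisfies (ii). For (iii), replace $Q$ in this walk by the path which Lemma~\ref{LemmaAbsorber} gives for $U_0\cup U$.
\end{proof}

Whenever we apply this lemma we write $z=\overline{U_0}$. Counting the vertices and colours of the walk in (ii) gives
\begin{equation}\label{EqWeight}
\wt(z)=|V(G)\setminus W|-|C(G)\setminus W|-1,
\end{equation}
where $C(G)$ is the set of colours of $G$.

\section{Long rainbow cycle}\label{SectionCycle}
In this section we prove Theorem~\ref{TheoremCycle}. By Lemma~\ref{LemmaCompletion}, the task is to cancel the vector $z$ by leaving out at most two vertices and a suitable number of colours. If there are at least $n$ colours, then two colours can be left out, and this is enough. In a $1$-factorization only one colour can be left out, and vertices contribute only even multiples, so we will have to control $z$ modulo $2$.

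From now on a vector $y$ is \emph{short} if $|y|=O(n^{0.9})$, and $y\approx y'$ means $\|y-y'\|=O(n^{0.9})$. Each argument combines only boundedly many such relations. Every short vector is $\approx$ a reduced one.

In every application of Lemma~\ref{LemmaCompletion} we put the following families in the list. For each reduced vector $\kappa$ of weight $-1$, $1/2$ or $2$, and each integer $0\leq r\leq n$, we take a family of $n^{0.99}$ disjoint pairs $\{p,p'\}$ of core points with $\|p+p'-\kappa\|\leq r$, if there is one. Thus $X$ has the following property.
\begin{itemize}
\item[($*$)] Let $\kappa$ be a short vector. If there are $n/100$ disjoint pairs $\{p,p'\}$ of core points with $p+p'\approx\kappa$, then $X$ contains $n^{0.95}$ disjoint pairs with $p+p'\approx\kappa$.
\end{itemize}

\begin{lemma}\label{LemmaDichotomy}
Let $\kappa$ be a short vector of weight $-1$. Either there are $n/50$ disjoint pairs $\{v,v'\}$ of core vertices with $v+v'\approx\kappa$, or $2v\approx\kappa$ for every core vertex $v$.
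\end{lemma}
\begin{proof}
Take the injection of Lemma~\ref{LemmaArithmetic}(b). If it moves at least $n/10$ vertices, then the first alternative holds. Otherwise it fixes more than $0.8n$ vertices, and each fixed vertex $t$ has $2t\approx\kappa$. Given a core vertex $v$, choose a core edge $vt$ with $t$ fixed, and then a core edge $xy$ of the same colour with $x,y$ fixed. Then $v\approx x+y-t$, and so $2v\approx\kappa$.
\end{proof}

\subsection*{At least $n$ colours}
We reduce this case to a full graph in a standard way (compare \cite{Mont}), using the next two results.

\begin{theorem}[Montgomery, Pokrovskiy and Sudakov, \cite{MPS}]\label{TheoremMPS}
There is $\alpha>0$ such that the following holds whenever $n^{-\alpha}/\alpha\leq\eta<1$. If at most $(1-\eta)n$ colours of a properly coloured $K_n$ have more than $(1-\eta)n/2$ edges, then there are $(1-\eta)n/2$ edge-disjoint rainbow Hamiltonian cycles.
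\end{theorem}

\begin{theorem}[Gy\'arf\'as and S\'ark\"ozy, \cite{GS}]\label{TheoremGS}
A properly coloured graph with minimum degree $\delta$ and at least $4\delta-3$ vertices has a rainbow matching with $\delta$ edges.
\end{theorem}

We now set $\gamma=\min(10^{-3},\alpha/4)$.

\begin{lemma}\label{LemmaReduction}
Suppose that a properly coloured $K_n$ has at least $n$ colours and no rainbow Hamiltonian cycle. Then it contains a rainbow path $R$ and an $n^{-\gamma}$-full subgraph $G$ with the following properties. The vertices of $G$ are all the vertices except the interior vertices of $R$, no colour of $G$ occurs on $R$, and $|C(G)|=|V(G)|-1$.
\end{lemma}
\begin{proof}
Let $\eta=n^{-3\gamma}$. Call a colour \emph{large} if it has more than $(1-\eta)n/2$ edges, and \emph{small} otherwise. By Theorem~\ref{TheoremMPS}, the number $q$ of large colours satisfies $(1-\eta)n<q\leq n/(1-\eta)$. Hence at most $\eta n^2$ edges have small colours. Call a vertex \emph{poor} if it lies in more than $\sqrt\eta\,n$ of these edges. There are at most $2\sqrt\eta\,n$ poor vertices.

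Let $k=\max(n-q,0)$. We claim that there is a rainbow path forest with $k$ edges, all of small colours. Suppose that $k>0$. The edges of small colours form a graph with minimum degree between $k-1$ and $2\eta n$. By Theorem~\ref{TheoremGS} it has a rainbow matching with $k-1$ edges. There are at least $k$ small colours, and adding any edge of an unused small colour to the matching gives the forest.

Greedily joining pieces by paths of length two in $K_n$, we get a rainbow path $R$ with $e(R)=O(\sqrt\eta\,n)$ edges which contains this forest and has all the poor vertices in its interior. At least $q-(e(R)-k)\geq n-e(R)$ large colours do not occur on $R$. Keep exactly $n-e(R)$ of them, and delete all other colours and the interior vertices of $R$. The resulting graph $G$ has $n-e(R)+1$ vertices and is $O(\sqrt\eta)$-full.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremCycle} when there are at least $n$ colours]
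Suppose that there is no rainbow Hamiltonian cycle, and take $R$ and $G$ from Lemma~\ref{LemmaReduction}. Apply Lemma~\ref{LemmaCompletion} to the ends $a,b$ of $R$, with $W=X_0=\emptyset$. By (\ref{EqWeight}), $\wt(z)=0$. Choose two vertices $v_1,v_2\in X$, and apply Lemma~\ref{LemmaDichotomy} to $\kappa=z+2v_1+2v_2-2v_0$.

If $2v\approx\kappa$ for every core vertex $v$, then $z=\kappa+2v_0-2v_1-2v_2\approx0$. Then (iii) with $U=\emptyset$ closes $R$ into a rainbow Hamiltonian cycle, a contradiction. So there are $n/50$ disjoint pairs with $v+v'\approx\kappa$. For all but $O(\eps n)$ of them, $v_0v$ and $v_0v'$ are core edges, and their colours satisfy $c+c'\approx-2v_0-\kappa=-z-2v_1-2v_2$. By ($*$), $X$ contains two colours $c,c'$ with this property. Now (iii) with $U=\{v_1,v_2,c,c'\}$ closes $R$ into a rainbow cycle of length $n-2$.
\end{proof}

\subsection*{$1$-factorizations}
Now let $G$ be a $1$-factorization of $K_n$, which is certainly $n^{-\gamma}$-full. Let $\Gamma$ be the quotient of the group of vectors by the subgroup generated by the core triples, the vertex $v_0$ and all vectors $2y$. Let $f$ be the quotient map. Then $\Gamma$ is a vector space over $\mathbb F_2$, and vectors at finite distance have the same image.

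Each $g\in\Gamma$ is the image of a vector of weight zero. So Lemma~\ref{LemmaArithmetic}(a) gives an injection $t\mapsto t'$, defined on $(1-O(\eps))n$ core vertices, with $f(t')=f(t)+g$. We call it a \emph{translation} by $g$. In particular $|\Gamma|\leq n^2$.

\begin{lemma}\label{LemmaHalving}
If $y$ is a short vector with $\wt(y)\in\{0,1,2\}$ and $f(y)=0$, then $y\approx2y'$ for some short vector $y'$.
\end{lemma}
\begin{proof}
We may assume that $y$ is reduced, so that $|y|=O(1)$. Write $y$ as an integer combination of core triples plus $kv_0+2y_0$. Since $\wt(y)$ is an integer, $k$ is even. Hence, modulo $2$, the coordinates $1,\dots,K$ of $w(y)$ lie in the span of those of the vectors $w(e)$, over core triples $e$. This span has dimension at most $K$. So for some $r\leq K$ we can write $w(y)=w(e_1)+\dots+w(e_r)+2x$, where $x\in\frac12\mathbb Z\times\mathbb Z^K$ has entries $O(\log n)$. Applying $\phi$ and Lemma~\ref{LemmaCoordinates}(b) gives $\|y-2\phi(x)\|=O(\log^3n)$.
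\end{proof}

Say that the core has \emph{exponent two} if $\|2u-2u'\|\leq\log n$ for all core vertices $u,u'$.

Given $a,b,W$ and $X$ as in Lemma~\ref{LemmaCompletion}, a \emph{bridge} is a rainbow path from $a$ to $b$ of length $O(\log n)$ whose other points lie in $W\cup X$ and include all the vertices of $W$. We write $U(R)$ for the set of points of $X$ on a bridge $R$.

\begin{lemma}\label{LemmaBridge}
Let $R$ be a bridge, and let $U'$ consist of $U(R)$ and at most one further colour of $X$. Suppose that $f(z+\overline{U'})=0$. Let $s$ be the number of colours of $W\cup U'$ which are not on $R$. If $s=1$, or if $s=0$ and the core has exponent two, then there is a rainbow cycle of length at least $n-2$.
\end{lemma}
\begin{proof}
The path $R$ has one more colour than it has interior vertices. So by (\ref{EqWeight}), the vector $y=z+\overline{U'}$ has weight $s+1$. By Lemma~\ref{LemmaHalving}, $y\approx2y'$ for a short vector $y'$.

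Suppose that $s=1$, and apply Lemma~\ref{LemmaDichotomy} to $-y'$. There are distinct vertices $v_1,v_2\in X\setminus U'$ with $2v_1+2v_2\approx-2y'$. In the first alternative this follows from ($*$), and in the second any two vertices will do. Then (iii) with $U=U'\cup\{v_1,v_2\}$ closes $R$ into a rainbow cycle of length $n-2$.

Suppose that $s=0$, and take any vertex $v\in X\setminus U'$. Then $y'+v$ has weight zero, so $y'+v\approx u-u'$ for some core vertices $u,u'$. Hence $y+2v\approx2u-2u'\approx0$, and $U=U'\cup\{v\}$ gives a rainbow cycle of length $n-1$.
\end{proof}

Every point $p$ lies in at least $n/3$ triples $\{p,q,q'\}$ in which $q,q'$ are core points. Call $f(q)+f(q')$ the \emph{value} of such a triple at $p$. We say that $p$ is \emph{tame} if some value is taken at least $\log^2n$ times, and then we let $f(p)$ be such a value. Core points are tame, and for them we keep the original $f(p)$. A point which is not tame is \emph{wild}.

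\begin{proof}[Proof of Theorem~\ref{TheoremCycle} for $1$-factorizations]
\mbox{}

\medskip\noindent{\bf Case 1: there is a wild point $p$.}
Fix a collection $\mathcal T$ of $n/(3\log^2n)$ triples $\{p,q,q'\}$ with distinct values at $p$, naming their points so that $q$ is a vertex. In particular $|\Gamma|\geq n/(3\log^2n)$.

\begin{claim}
For each $\tau\in\Gamma$ there are $n^{0.99}$ disjoint three-element sets $\{q,q',c\}$ such that $\{p,q,q'\}\in\mathcal T$, $c$ is a core colour, and $f(q)+f(q')+f(c)=\tau$.
\end{claim}
\begin{proof}
Suppose that $g\neq0$ is not the image of a core colour. A translation by $g$ gives at least $n/2$ ordered pairs of core vertices with $f(t)+f(t')=g$, and none of these is a core edge. Only $O(\eps n^2)$ edges are not core edges, so there are $O(\eps n)$ such elements $g$.

Next let $\Phi$ be the set of core vertices with image $\tau$. A translation is defined on all but $O(\eps n)$ vertices of $\Phi$, and translations by different elements send $\Phi$ to disjoint sets. Hence $|\Phi|\leq n/|\Gamma|+O(\eps n)=O(\eps n)$.

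Thus for all but $O(\eps n)$ triples of $\mathcal T$ we have $q\notin\Phi$, and there is a core colour $c$ with $f(c)=\tau+f(q)+f(q')$. Here $c\neq q'$, because $q\notin\Phi$. Different triples give different colours $c$, so each set $\{q,q',c\}$ meets at most two others. The claim follows.
\end{proof}

Add these families to the list in Lemma~\ref{LemmaCompletion}, and take $X_0=\emptyset$. If $p$ is a colour, let $a,b$ be core vertices and let $W=\{p\}$. If $p$ is a vertex, let $a$ be a core vertex, $b=p$ and $W=\emptyset$.

Any triple of $\mathcal T$ with $q,q'\in X$ extends to a bridge $R$, by core connectors from $X$ which avoid any given colour. We join $a$ to $q$, and if $p$ is a colour we also join $q'$ to $b$. By (\ref{EqConnector}),
\begin{equation}\label{EqWild}
f\big(\overline{U(R)}\big)=f(q)+f(q')+\tau_0,
\end{equation}
where $\tau_0=f(a)+f(b)$ if $p$ is a colour and $\tau_0=f(a)$ if $p$ is a vertex. Take a set $\{q,q',c\}\subseteq X$ from the family for $\tau=f(z)+\tau_0$, and build such a bridge avoiding $c$. Lemma~\ref{LemmaBridge} applies to $U'=U(R)\cup\{c\}$, with $s=1$.

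\medskip\noindent{\bf Case 2: all points are tame.}
For a triple $e$ put $\delta(e)=\sum_{p\in e}f(p)$. Choose a maximal sequence of disjoint triples $e_i=\{x_i,y_i,c_i\}$, $1\leq i\leq k$, for which the $\delta(e_i)$ are linearly independent. Here $c_i$ is the colour of $e_i$, and $0\leq k\leq2\log n$. Let $H$ be the span of the $\delta(e_i)$. By maximality, $\delta(e)\in H$ for every triple $e$ which is disjoint from all the $e_i$. Let $\sigma$ be the sum of $f(c)$ over all $n-1$ colours.

\begin{claim}
Either $\sigma\in H$ and the core has exponent two, or there is a colour $c^*\notin\{c_1,\dots,c_k\}$ with $f(c^*)\in\sigma+H$.
\end{claim}
\begin{proof}
Suppose that the first alternative fails. Then each $g\in\sigma+H$ has a translation without fixed points. This is automatic for $g\neq0$. If $0\in\sigma+H$, choose core vertices with $\|2u-2u'\|>\log n$, and use the map which Lemma~\ref{LemmaArithmetic}(a) gives for $2u-2u'$.

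So there are at least $0.9\cdot2^kn>kn$ ordered pairs $(t,t')$ of distinct core vertices, outside all the $e_i$, with $f(t)+f(t')\in\sigma+H$. At most $kn$ ordered pairs have a colour in $\{c_1,\dots,c_k\}$. Let $c^*$ be the colour of one of the remaining pairs. Its triple has $\delta\in H$, so $f(c^*)\in\sigma+H$.
\end{proof}

Let $W$ consist of the points of $e_1,\dots,e_k$, together with $c^*$ if the first alternative fails. In both situations the element
$$\sigma'=\sum_{c\notin W}f(c)+\sum_{i=1}^kf(c_i)$$
lies in $H$. Choose core vertices $a,b\notin W$.

Call a rainbow path \emph{neutral} if all its edges have $\delta=0$ and all its points other than its ends are core points. Every point lies in $\log^2n$ triples with $\delta=0$ whose other two points are core points. Therefore, avoiding any $O(\log n)$ given points, we can join any two vertices by a neutral path of length four. We use one such triple at each end and a core connector in between.

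Put $y_0=a$ and $x_{k+1}=b$, and join $y_{i-1}$ to $x_i$ by a neutral path for each $1\leq i\leq k+1$. For each $i\leq k$ choose an edge $x'_iy'_i$ of colour $c_i$ with core ends and $\delta=0$. Join $x_i$ to $x'_i$ and $y'_i$ to $y_i$ by neutral paths, to get a \emph{detour} from $x_i$ to $y_i$. We make all the new points distinct and outside $W\cup\{a,b\}$. Let $X_0$ be the set of these points, and apply Lemma~\ref{LemmaCompletion}.

For $I\subseteq\{1,\dots,k\}$, let $R_I$ be the bridge which goes from $x_i$ to $y_i$ along the edge $e_i$ if $i\in I$, and along the detour otherwise. Summing $\delta$ over its edges gives
\begin{equation}\label{EqTame}
\sum_{i\in I}\delta(e_i)=f(a)+f(b)+\sum_{i=1}^kf(c_i)+f\big(\overline{U(R_I)}\big).
\end{equation}
The walk in (ii) avoids $W$, so each of its edges has $\delta\in H$. Summing $\delta$ over this walk shows that the element
$$\theta=f(a)+f(b)+\sum_{c\notin W}f(c)+f(z)$$
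lies in $H$. Adding the last two equations, we get
$$f\big(z+\overline{U(R_I)}\big)=\theta+\sigma'+\sum_{i\in I}\delta(e_i).$$
Since $\theta+\sigma'\in H$, this vanishes for some $I$. Lemma~\ref{LemmaBridge} now applies to $U'=U(R_I)$. We have $s=1$ if $c^*$ was chosen, and otherwise $s=0$ and the core has exponent two.
\end{proof}

\section{Rainbow Hamiltonian path}
We keep the conventions of Section~\ref{SectionCycle}. An end of a path lies in only one of its edges, so we can now cancel $z$ by choosing the ends, without leaving out any vertex. The case of at least $n$ colours is due to Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP}. We include it because it takes only a few more lines.

\begin{proof}[Proof of Theorem~\ref{TheoremPath}]
Suppose that there is no rainbow Hamiltonian path.

First assume that there are at least $n$ colours. Take $R$ and $G$ from Lemma~\ref{LemmaReduction}, let $a,b$ be the ends of $R$, and let $b'$ be a third vertex, chosen in the core. Apply Lemma~\ref{LemmaCompletion} to the ends $b,b'$, with $W=\{a\}$ and $X_0=\emptyset$. By (\ref{EqWeight}), the vector $\kappa=b'-z$ has weight $1/2$. Let $t\mapsto t'$ be the map of Lemma~\ref{LemmaArithmetic}(a) for $-\kappa-v_0$. The pairs $\{t,v_0\circ t'\}$ in which $v_0t'$ is a core edge are disjoint, and have sum $\approx\kappa$. By ($*$), $X$ contains a vertex $v$ and a colour $c$ with $v+c\approx\kappa$. Choose a core connector $S\subseteq X\setminus\{v,c\}$ for $b',v$, and put $U=S\cup\{v,c\}$. By (\ref{EqConnector}), $\overline U\approx v+c-b'\approx-z$. So $R$, the path from (iii), and $S$ form a rainbow Hamiltonian path ending at $v$, a contradiction.

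Hence we have a $1$-factorization. Choose $a,b,W,X_0$ and the list as in the relevant case of the proof of Theorem~\ref{TheoremCycle}, except that we do not put any colour $c^*$ into $W$. Choose a further core vertex $a'$ outside $W\cup X_0\cup\{a,b\}$. Apply Lemma~\ref{LemmaCompletion} to the ends $a',b$, with $W\cup\{a\}$ in place of $W$. The paths from $a$ to $b$ which we built as bridges are still available, and each of them contains all of $W$. For such a path $R$, put
$$\kappa(R)=a+a'-z-\overline{U(R)}.$$
By (\ref{EqWeight}), this vector has weight $-1$.

Suppose that there are $n/100$ disjoint pairs of core vertices with $v+v'\approx\kappa(R)$. By ($*$) we can choose one in $X\setminus U(R)$. Choose also core connectors $S$ for $a,v$ and $S'$ for $a',v'$ inside $X$, disjoint from each other and from $U(R)\cup\{v,v'\}$. By (\ref{EqConnector}), the set $U=U(R)\cup S\cup S'\cup\{v,v'\}$ has $z+\overline U\approx0$. So (iii) gives a rainbow Hamiltonian path from $v$ to $v'$, a contradiction.

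Thus there is no such family of pairs. By Lemma~\ref{LemmaDichotomy}, $2v\approx\kappa(R)$ for every core vertex $v$, and in particular $f(\kappa(R))=0$. So $f\big(\overline{U(R)}\big)$ is the same for all our paths $R$. By (\ref{EqWild}) this is impossible in Case 1, since $X$ contains pairs $\{q,q'\}$ with different values. By (\ref{EqTame}) it is impossible in Case 2 if $k\geq1$. Therefore all points are tame and $k=0$, which means that
$$f(x\circ y)=f(x)+f(y)\qquad\text{for every edge }xy\text{ of }K_n.$$

Suppose that some colour $c$ has $f(c)=0$. At least $n/3$ of its edges $vv'$ have core ends, and each of these has $f(v-v')=0$. By Lemmas~\ref{LemmaHalving} and~\ref{LemmaArithmetic}(a), $v-v'\approx2u-2u'$ for some core vertices $u,u'$. Since $2u\approx\kappa(R)\approx2u'$, we get $v\approx v'$, and so $v+v'\approx\kappa(R)$. This is a family of pairs which we have just excluded.

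Hence $f$ is injective on the vertices. Every colour occurs at $v_0$, and $f(v_0)=0$. So $f$ maps the colours bijectively onto the non-zero elements of $f(V(K_n))$, and this set is closed under addition. It is therefore a subspace of $\Gamma$, and $f$ is an isomorphism to the binary colouring on it.
\end{proof}

\section{Concluding remarks}
Theorems~\ref{TheoremCycle} and~\ref{TheoremPath} are proved only for large $n$, and the threshold which the proofs give is enormous. Question~\ref{Question} and Andersen's conjecture remain open for smaller $n$.

It would be interesting to know which colourings are extremal in Theorem~\ref{TheoremCycle}. Our example has $n+1$ colours, and we do not know whether every large $1$-factorization has a rainbow cycle of length $n-1$. Such a cycle uses every colour and misses a single vertex. In Lemma~\ref{LemmaBridge} one missing vertex was enough only when the core has exponent two. In general we needed two, because the set $X$ is too small to offer a single vertex for each possible value of $z$.

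\end{document}
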